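\documentclass[10pt,reqno]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\gfr}{\mathfrak{g}}
\newcommand{\hfr}{\mathfrak{h}}
\DeclareMathOperator{\Char}{Char}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm1}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Integration by Quadratures and Calabi--Yau Metrics}
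\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which closed algebraic differential forms, of any degree, can be integrated by quadratures. We show that exponentials never help: if such a form has a Liouvillian primitive, then it has one that is linear in iterated integrals of algebraic $1$-forms. A holomorphic form on a projective manifold has a Liouvillian primitive exactly when, on a generically finite cover, it lies in the ideal generated by the holomorphic $1$-forms. As a consequence, we exhibit specific Calabi--Yau threefolds over $\Q$ whose Ricci-flat K\"ahler metrics cannot be expressed by quadratures on any open set. They include the quintic $2\sum x_i^5=5\prod x_i$, and all rigid Calabi--Yau threefolds over $\Q$ whose modular form has no complex multiplication.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

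A function is \emph{expressible by quadratures}, or \emph{Liouvillian}, if it is obtained from the coordinates by finitely many algebraic operations, exponentiations and integrations. All elementary functions are Liouvillian, and so are abelian integrals, polylogarithms and the error function. This is the classical meaning given to the words ``closed formula'' in the theory of differential equations.

\medskip

The model for all results on closed formulas is the following theorem, which goes back to Abel and Liouville. For its version in several variables, see \cite{CR75} and \cite{Ros76}.

\begin{thm1}[Liouville's Theorem]
If a closed algebraic $1$-form has an elementary primitive, then it has a primitive of the form $f_0+\sum c_i\log f_i$, where the $f_i$ are algebraic functions and the $c_i$ are constants.
\end{thm1}

Thus exponentials are useless, and logarithms appear only linearly. For quadratures there is no corresponding question in degree one, since a primitive of a closed algebraic $1$-form is Liouvillian by definition. The situation changes for multiple integrals. The form $\frac{dx}{x}\wedge\frac{dy}{y}$ has the primitive $\log x\,\frac{dy}{y}$, and the holomorphic $2$-form of an abelian surface can be integrated by means of abelian integrals. For the holomorphic $2$-forms on a surface in $\PP^3$, no such formula is in sight. One cannot simply integrate in one variable at a time, because abelian integrals are in general not Liouvillian functions of their parameters.

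\begin{prob}\label{prob:quadratures}
Determine which closed algebraic $p$-forms, $p\ge2$, have a Liouvillian primitive, and find the shape of such a primitive.
\end{prob}

We refer to \cite{CCW} for a recent account of the symbolic integration of differential forms. The closest structure theorems for Liouvillian functions of several variables that we know concern first integrals of vector fields. They are due to Singer \cite{Sin92} in the plane, and to Aziz, Christopher, Pantazi and Walcher \cite{ACPW} in higher dimensions.

\medskip

Problem~\ref{prob:quadratures} is tied to a well-known question in K\"ahler geometry. By Yau's theorem, every K\"ahler class on a compact Calabi--Yau manifold contains a Ricci-flat metric. These metrics can be approximated numerically \cite{Don09}, and series expansions have been proposed for K3 surfaces \cite{KTZ}. No closed formula is known outside the flat case \cite[\S4.2]{BHJ}, and it is widely believed that none exists \cite{DKLR}. As we shall see, a Liouvillian formula for the metric would produce a Liouvillian primitive of the holomorphic volume form.

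Let us fix the terminology. Let $X$ be a smooth irreducible variety of dimension $n$, and let $z_1,\dots,z_n\in\C(X)$ be local coordinates at some point. Coefficients of forms are taken with respect to $dz_1,\dots,dz_n$.

\begin{defn}\label{def:liouvillian}
A field of meromorphic germs at this point is \emph{Liouvillian} if it is the top of a tower
$$
\C(X)=F_0\subset F_1\subset\dots\subset F_r,\qquad F_{s}=F_{s-1}(y_s),
$$
where each $y_s$ is algebraic over $F_{s-1}$, or else one of the forms $dy_s$, $dy_s/y_s$ has its coefficients in $F_{s-1}$. A form $\omega$ \emph{has a Liouvillian primitive} if, near some point, $\omega=d\eta$ with the coefficients of $\eta$ in a Liouvillian field.
\end{defn}

Our first result is the analogue of Liouville's Theorem for quadratures. It holds in every degree and with no restriction on the poles. The role of the logarithms is played by Chen's iterated integrals, which are recalled in Section~\ref{sec:background}.

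\begin{thm}\label{thm:structure}
A closed rational $p$-form $\omega$ on $X$, $p\ge2$, has a Liouvillian primitive if and only if there is a smooth affine variety $U'$, \'etale over $X$, on which
$$
\omega=d\Big(\sum_\nu I_\nu\,\eta_\nu\Big).
$$
Here the sum is finite, the $\eta_\nu$ are regular algebraic $(p-1)$-forms on $U'$, and the $I_\nu$ are homotopy invariant iterated integrals of regular algebraic $1$-forms on $U'$.
\end{thm}

For forms of the first kind, ordinary abelian integrals suffice, and the criterion is purely geometric.

\begin{thm}\label{thm:firstkind}
A holomorphic $p$-form $\omega$ on a projective manifold $X$, $p\ge2$, has a Liouvillian primitive if and only if there are a projective manifold $Y$ and a generically finite surjective morphism $f:Y\to X$ such that
$$
f^*\omega=\sum_i\theta_i\wedge\eta_i,\qquad \theta_i\in H^0(Y,\Omega^1_Y),\quad \eta_i\in H^0(Y,\Omega_Y^{p-1}).
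$$
\end{thm}

In particular, a holomorphic $2$-form can be integrated by quadratures exactly when, on a cover, it is pulled back from an abelian variety.

Since the condition in Theorem~\ref{thm:firstkind} is algebraic, Galois representations can be used to test it on a single given variety. We call a K\"ahler metric on $X$ \emph{Liouvillian} on an open set if, near a point of that set, its coefficients are of the form $g_{ij}(z,\bar z)$, with the functions $g_{ij}(z,w)$ in a Liouvillian field on $X\times\overline X$.

\begin{thm}\label{thm:metrics}
Let $X$ be one of the following Calabi--Yau threefolds:
\begin{itemize}
\item[-] the Dwork quintic $X_\psi=\{x_0^5+\dots+x_4^5=5\psi\,x_0\cdots x_4\}\subset\PP^4$, with $\psi\in\Q\setminus\Z[\frac15]$;
\item[-] a rigid Calabi--Yau threefold over $\Q$ whose newform has no complex multiplication;
\item[-] a smooth quintic threefold over $\Q$ whose coefficients lie outside a certain thin set, in the sense of Hilbert's irreducibility theorem.
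\end{itemize}
Then the holomorphic volume form of $X$ has no Liouvillian primitive, and no Ricci-flat K\"ahler metric on $X$ is Liouvillian on any open set.
\end{thm}

Theorems~\ref{thm:structure} and~\ref{thm:firstkind} answer Problem~\ref{prob:quadratures}. Theorem~\ref{thm:metrics} does not settle the question on metrics for every Calabi--Yau manifold, and it says nothing about formulas involving non-Liouvillian functions such as theta functions. The obstruction vanishes for the Fermat quintic, and conjecturally for all projective K3 surfaces (Remark~\ref{rem:limits}). Hence we leave the following question open.

\begin{prob}
Can a non-flat Ricci-flat K\"ahler metric on a projective manifold be Liouvillian? In particular, is the metric of the Fermat quintic threefold Liouvillian?
\end{prob}

\medskip

All varieties are complex, and cohomology has complex coefficients unless others are indicated.

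In Section~\ref{sec:triangular}, we descend a Liouvillian tower, and obtain a primitive with values in a triangular algebraic connection. Section~\ref{sec:background} collects what we need on iterated integrals and on local systems of rank one. In Section~\ref{sec:closed}, we replace the diagonal characters of the connection by characters of finite order, and deduce Theorem~\ref{thm:structure}. Theorem~\ref{thm:firstkind} follows in Section~\ref{sec:firstkind} from a weight argument. Section~\ref{sec:CY} is devoted to Theorem~\ref{thm:metrics}.

\section{Triangular connections over Liouvillian fields}\label{sec:triangular}

In this section, we turn a Liouvillian primitive into an algebraic object. We remove one generator of the tower at a time by a series expansion. This is a standard device in Liouville's theory; compare \cite{Sin92} and \cite{ACPW}. Here we apply it to connections rather than to single functions.

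Set $K=\C(X)$, and fix a closed rational $p$-form $\omega$. By a \emph{differential field} we mean an extension $F$ of $K$ with commuting derivations $\partial_1,\dots,\partial_n$ that extend the $\partial/\partial z_i$. They extend uniquely to the algebraic closure $\overline F$. Let $\Omega_F^\bullet$ be the complex of forms in $dz_1,\dots,dz_n$ with coefficients in $F$.

A \emph{connection} over $F$ is a finite-dimensional $F$-vector space $V$ with commuting operators $\nabla_1,\dots,\nabla_n$ that satisfy the Leibniz rule. We write $H^\bullet(V)$ for the cohomology of its de Rham complex $(\Omega_F^\bullet\otimes V,\nabla)$. Extensions of connections are classified by $\Ext^1(V,V')=H^1(V^*\otimes V')$. A connection is \emph{triangular} if it is a successive extension of connections of rank one.

\begin{defn}
The form $\omega$ \emph{dies over $F$} if there are a triangular connection $V$ over $F$, a horizontal vector $v\ne0$ in $V$, and $\eta\in\Omega_F^{p-1}\otimes V$ such that $\nabla\eta=\omega\otimes v$.
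\end{defn}

\begin{lem}\label{lem:laurent}
Let $F\subset E=F((u))$ be differential fields. Assume that the derivations act termwise on Laurent series, and that $du/u$ has coefficients in $F[[u]]$. If $\omega$ dies over $E$, then it dies over $F$.
\end{lem}

\begin{proof}
The derivations preserve $u^lF[[u]]$ for every $l\in\Z$. Call a rank one connection $(E,d+\theta)$ \emph{bounded} if the coefficients $\theta_i$ of $\theta$ lie in $F[[u]]$. This does not depend on the basis, because $dh/h$ has coefficients in $F[[u]]$ for all $h\in E^*$.

Suppose that some $\theta_i$ has a pole. Then $\theta_i^{-1}\partial_i$ strictly increases the order in $u$, so $\partial_i+\theta_i$ is bijective on $E$. The de Rham complex is the Koszul complex of the commuting operators $\partial_j+\theta_j$, and it is therefore acyclic. The tensor product of a bounded and an unbounded connection is unbounded. Hence there are no nontrivial extensions between the two kinds, in either direction.

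Now let $(V,v,\eta)$ be as in the definition, over $E$. By induction on the rank, $V=V_b\oplus V_u$, where the composition factors of $V_b$ are bounded and those of $V_u$ are unbounded. Since $H^0(V_u)=0$, we have $v\in V_b$. After projecting $\eta$, we may assume that $V=V_b$.

Choose a basis of $V$ with $\nabla e_j=\sum_{i\le j}a_{ij}e_i$. Replacing each $e_j$ by $u^{Nj}e_j$ adds $Nj\,du/u$ to $a_{jj}$, and multiplies $a_{ij}$ by $u^{N(j-i)}$ for $i<j$. Taking $N$ large, we may assume that all the $a_{ij}$ have coefficients in $F[[u]]$. Set $\Lambda=\bigoplus_jF[[u]]e_j$. Then every $u^l\Lambda$ is stable under the $\nabla_i$.

Choose $k$ so large that $v$ and the coefficients of $\eta$ lie in $u^{-k}\Lambda$, while $v\notin u^k\Lambda$. The quotient
$$
V'=u^{-k}\Lambda/u^k\Lambda
$$
is a connection over $F$. It is triangular, since each $u^l\Lambda/u^{l+1}\Lambda$ is triangular in the basis $(u^le_j)_j$. The image of $v$ in $V'$ is nonzero and horizontal, and the equation $\nabla\eta=\omega\otimes v$ passes to $V'$.
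\end{proof}

\begin{prop}\label{prop:descent}
If $\omega$ has a Liouvillian primitive, then it dies over a finite extension of $K$.
\end{prop}

\begin{proof}
Take a tower as in Definition~\ref{def:liouvillian}. The form $\omega$ dies over $\overline F_r$, with $V=\overline F_r$ and $v=1$. We show that if it dies over $\overline F_s$, then it dies over $F=\overline F_{s-1}$. We may assume that $y=y_s$ is transcendental over $F$.

The data $(V,v,\eta)$ and a flag of $V$ are defined over a finite extension $F'$ of $F(y)$. By Puiseux's theorem, $F'$ embeds over $F(y)$ into $E=F((u))$, where $u^e=1/y$ for some $e\ge1$. We have $dy=\theta$ or $dy=y\theta$, with $\theta\in\Omega_F^1$. Extend the derivations of $F$ termwise to $E$ by the rule
$$
\frac{du}{u}=-\frac1e\,\frac{dy}{y}.
$$
The right hand side equals $-u^e\theta/e$ or $-\theta/e$, so it has coefficients in $F[[u]]$. It is closed, so the extended derivations commute. They agree with the given ones on $F(y)$, hence on the algebraic extension $F'$. Thus $\omega$ dies over $E$, and Lemma~\ref{lem:laurent} applies.

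By descending induction, $\omega$ dies over $\overline K$, and therefore over a finite extension of $K$.
\end{proof}

\section{Background on iterated integrals and jump loci}\label{sec:background}

In this section, $U$ is a smooth connected affine variety with a base point $x$. By Grothendieck's theorem \cite{Gro66}, the complex $\Omega^\bullet(U)$ of regular algebraic forms computes $H^\bullet(U)$.

\subsection{The bar differential}
We write tensor products of homogeneous forms as words $c_0|\cdots|c_k$. Set $\epsilon_s=\sum_{t<s}(\deg c_t-1)$. The bar differential is
\begin{equation}\label{eq:bar}
D(c_0|\cdots|c_k)=\sum_{s=0}^k(-1)^{\epsilon_s}\,c_0|\cdots|dc_s|\cdots|c_k
+\sum_{s=0}^{k-1}(-1)^{\epsilon_{s+1}}\,c_0|\cdots|c_s\wedge c_{s+1}|\cdots|c_k.
\end{equation}
It satisfies $D^2=0$. All the signs are positive when $c_0,\dots,c_{k-1}$ are $1$-forms.

\subsection{Iterated integrals}\label{sub:iterated}
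Let $R^\bullet\subset\Omega^\bullet(U)$ be the subcomplex in which $R^0=0$, $R^1$ is a fixed complement of $d\cO(U)$, and $R^i=\Omega^i(U)$ for $i\ge2$. It is closed under products, and it computes $H^\bullet(U,x)$. The space of \emph{integrable words} of length at most $m$ is
$$
\cI_m=\Big\{w\in\bigoplus_{k=0}^m(R^1)^{\otimes k}\ \Big|\ Dw=0\Big\}.
$$
It contains the empty word $1$. It is finite-dimensional, because $\cI_k/\cI_{k-1}$ embeds in $H^1(U)^{\otimes k}$. The rule
\begin{equation}\label{eq:nabla}
\nabla(a_1|\cdots|a_k)=a_k\otimes(a_1|\cdots|a_{k-1})
\end{equation}
defines a flat connection on $\cE_m=\cO_U\otimes\cI_m$. This connection is a successive extension of trivial ones. Hence its algebraic de Rham complex computes the cohomology $H^\bullet(U,\cE_m)$ of the associated local system.

We use the following two facts.
\begin{enumerate}
\item (Chen \cite{Che77}.) For $w\in\cI_m$, the iterated integral $\int_x^yw$ depends only on the homotopy class of the path from $x$ to $y$. Locally on $U$, the map $w\mapsto\int_x^yw$ transforms $\nabla$ into $d$. The local system of $\cE_m$ has fiber $(\C\pi_1(U;x,y)/J^{m+1})^*$ at $y$, where $J$ is the augmentation ideal.
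\item (Hain--Zucker \cite{HZ87}.) These local systems underlie an increasing sequence of admissible variations of mixed Hodge structure, starting with the constant variation $\Q(0)$. The quotient $\cE_k/\cE_{k-1}$ is constant, and it is a mixed Hodge substructure of $H^1(U)^{\otimes k}$, with equality for $k=1$.
\end{enumerate}
By (1) and induction on the length, the functions $\int_x^yw$ are Liouvillian. By \cite{Sai90}, the cohomology of an admissible variation carries a mixed Hodge structure, compatibly with long exact sequences.

\subsection{Jump loci}
For a smooth connected variety $M$, the algebraic group
$$
\Char(M)=\Hom(\pi_1(M),\C^*)
$$
parametrizes local systems of rank one. A \emph{torsion coset} is the translate of a subtorus by a point of finite order. The following theorem extends results of Simpson \cite{Sim93} and of Budur and Wang \cite{BW20}.

\begin{thm}[{Esnault--Kerz \cite[Theorem 1.6]{EK20}}]\label{thm:EK}
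Let $\cF$ be an arithmetic bounded constructible complex on $M$. For all $i$ and $j$, the set
$$
\{L\in\Char(M)\mid \dim H^i(M,\cF\otimes L)>j\}
$$
is a finite union of torsion cosets.
\end{thm}

Here \emph{arithmetic} means that $\cF$ has a model with coefficients in a number field, and that infinitely many of its $\ell$-adic realizations are invariant, up to isomorphism, under the automorphisms of $\C$ over a finitely generated field. We only need complexes whose terms are sums of constant sheaves $\C_Z$ on locally closed subvarieties, extended by zero, and whose differentials are signed sums of restriction maps. These are arithmetic, because the finitely many subvarieties involved are defined over a finitely generated field.

\section{Closed forms with a Liouvillian primitive}\label{sec:closed}

Let $\omega$ be a closed rational $p$-form with a Liouvillian primitive, where $2\le p\le n$. By Proposition~\ref{prop:descent}, we can find a smooth connected affine variety $U$, \'etale over $X$, a triangular flat connection $V$ on $U$, and regular $v$ and $\eta$ with
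\begin{equation}\label{eq:dies}
\nabla v=0,\qquad\nabla\eta=\omega\otimes v.
\end{equation}
A quotient of a triangular connection is triangular. So, after shrinking $U$, we may choose a basis $e_0=v,e_1,\dots,e_m$ of $V$ with $\nabla e_j=\sum_{i\le j}a_{ij}e_i$. Adding a trivial summand if necessary, we assume $m\ge1$.

The connection $V$ may have irregular singularities. This causes no difficulty, because we only use its monodromy. Let $L_i$ be the local system of horizontal analytic sections of its $i$-th graded piece. Then $L_0=\C$, and we obtain a point
$$
\chi_V=(L_1,\dots,L_m)\ \in\ \T:=\Char(U)^m.
$$
We first express \eqref{eq:dies} as a linear condition that depends only on $\chi_V$. Then we move this point in $\T$.

\subsection{A family of bar complexes}
Let $S\subset U$ be a general linear section of dimension $p-2$, and fix $x\in S$. By the Lefschetz theorem \cite[II.1.2]{GM88}, the pair $(U,S)$ is $(p-2)$-connected. Hence, for every local system $L$,
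\begin{equation}\label{eq:lefschetz}
H^i(U,S;L)=0\qquad\text{for } i\le p-2.
\end{equation}

Let $\chi=(L_1,\dots,L_m)$ be any point of $\T$, and set $L_0=L_{m+1}=\C$. For $0\le i<j\le m+1$, let $A_{ij}$ be the complex of smooth forms on $U$ with values in $L_i\otimes L_j^{-1}$ that pull back to zero on $x$ if $j\le m$, and on $S$ if $j=m+1$. The wedge product maps $A_{ij}\otimes A_{jl}$ to $A_{il}$. Set
$$
B(\chi)=\bigoplus_{I=\{i_1<\dots<i_k\}\subset\{1,\dots,m\}}A_{0i_1}\otimes A_{i_1i_2}\otimes\dots\otimes A_{i_k,m+1}.
$$
We give the word $c_0|\cdots|c_k$ the degree $\sum\deg c_s-k$, and use the differential \eqref{eq:bar}. The summand $A_{0,m+1}$, indexed by $I=\emptyset$, is a subcomplex. Let $C(\chi)$ be the quotient. The connecting homomorphism gives a map
$$
\delta_\chi:H^{p-1}(C(\chi))\longrightarrow H^p(U,S)\longrightarrow H^p(U).
$$

\begin{lem}\label{lem:massey}
The class $[\omega]\in H^p(U)$ lies in the image of $\delta_{\chi_V}$.
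\end{lem}

\begin{proof}
Write $\eta=\sum_{i=0}^m a_{i,m+1}e_i$. For $i<j$, we regard $a_{ij}$ as a holomorphic form with values in $L_i\otimes L_j^{-1}$. The diagonal terms of $\nabla$ are then absorbed in $d$. We have $a_{ij}\in A_{ij}$, since a $1$-form pulls back to zero on $x$, and a holomorphic $(p-1)$-form pulls back to zero on $S$. The flatness of $\nabla$ and \eqref{eq:dies} say that
$$
da_{ij}+\sum_{i<l<j}a_{il}\wedge a_{lj}=
\begin{cases}\omega&\text{if }(i,j)=(0,m+1),\\ 0&\text{otherwise.}\end{cases}
$$
Consider the element
$$
c=\sum_{I\ne\emptyset}a_{0i_1}|a_{i_1i_2}|\cdots|a_{i_k,m+1},
$$
of degree $p-1$. By the above equations, the components of $Dc$ with $I\neq\emptyset$ vanish. The remaining one is $\omega-da_{0,m+1}$. Thus $c$ is a cocycle of $C(\chi_V)$, and $\delta_{\chi_V}[c]=[\omega]$.
\end{proof}

\subsection{Passing to characters of finite order}
The next proof realizes $C(\chi)$ on a power of $U$. It is a twisted form of Beilinson's description of the unipotent fundamental group; see \cite[\S3]{DG05}.

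\begin{prop}\label{prop:torsion}
Let $N\subset H^p(U)$ be the sum of the images of the maps $\delta_\chi$, over all $\chi\in\T$ of finite order. Then $N$ contains the image of $\delta_\chi$ for every $\chi\in\T$.
\end{prop}

\begin{proof}
Let $M=U^{m+1}$, with coordinates $(x_0,\dots,x_m)$, and let $M^\circ=(U\setminus x)^m\times(U\setminus S)$. For a subset $I\subset\{1,\dots,m\}$ with $k$ elements, set
$$
\Delta_I=\{x_{i-1}=x_i\text{ for all } i\in\{1,\dots,m\}\setminus I\}\cong U^{k+1}.
$$
Since $x\in S$, we have $\Delta_I\cap M^\circ\cong(U\setminus x)^k\times(U\setminus S)$. Let $\cF^+$ be the complex on $M$ with
$$
\bigoplus_{|I|=k}\C_{\Delta_I\cap M^\circ}
$$
in degree $-k$, whose differential is the alternating sum of the restriction maps. Let $\cF$ be its quotient by the term of degree $0$. Finally, set
$$
L_\chi=(L_0\otimes L_1^{-1})\boxtimes\dots\boxtimes(L_m\otimes L_{m+1}^{-1}).
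$$
The map $\chi\mapsto L_\chi$ embeds $\T$ as a closed subgroup of $\Char(M)$. The restriction of $L_\chi$ to $\Delta_I$ is the external product of $L_0\otimes L_{i_1}^{-1},\dots,L_{i_k}\otimes L_{m+1}^{-1}$. In particular, it is canonically trivial on $\Delta_\emptyset\cong U$.

The sheaves of forms that define $A_{ij}$ resolve the extension by zero of $L_i\otimes L_j^{-1}$ from $U\setminus x$ or $U\setminus S$, compatibly with products. Their external tensor products on the $\Delta_I$, with the differential $D$, therefore form a complex quasi-isomorphic to $\cF^+\otimes L_\chi$. The natural map from $B(\chi)$ to its derived global sections is a quasi-isomorphism, by the K\"unneth formula for each $I$. In the same way,
$$
H^i(C(\chi))\cong H^i(M,\cF\otimes L_\chi).
$$
Under this identification, $\delta_\chi$ is induced by the morphism $\cF\to\C_{\Delta_\emptyset}[1]$, which does not depend on $\chi$.

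Fix $\chi_0\in\T$, and consider the locally closed subset
$$
Z=\{\chi\in\T\mid\dim H^i(C(\chi))=\dim H^i(C(\chi_0))\text{ for all }i\},
$$
with its reduced structure. The intersection of a torsion coset with the subgroup $\T$ is a finite union of torsion cosets. So, by Theorem~\ref{thm:EK}, $Z$ is a finite union of open subsets of torsion cosets. Consequently, the points of finite order are Zariski dense in $Z$.

Tensor $\cF$ with the universal local system over the ring $\cO(\T)$. Its derived global sections are represented by a bounded complex of finite free $\cO(\T)$-modules, as one sees from a finite triangulation adapted to $\cF$. The fiber of this complex at $\chi$ computes $H^\bullet(C(\chi))$. Its differentials have constant rank on $Z$. Hence the spaces $H^{p-1}(C(\chi))$ form a vector bundle on $Z$, and the $\delta_\chi$ form a morphism from this bundle to the trivial bundle with fiber $H^p(U)$.

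The induced morphism to the trivial bundle with fiber $H^p(U)/N$ vanishes at all points of finite order. It therefore vanishes on $Z$, and in particular at $\chi_0$.
\end{proof}

\begin{lem}\label{lem:unipotent}
Let $\chi\in\T$ have finite order, and let $\pi:U'\to U$ be a connected finite \'etale cover that trivializes $L_1,\dots,L_m$. Then the image of $\delta_\chi$ maps to zero in $H^p(U',\cE_m)$, where $\cE_m$ is the connection of \S\ref{sub:iterated} on $U'$.
\end{lem}

\begin{proof}
Choose $x'\in\pi^{-1}(x)$ and trivializations of the $\pi^*L_i$, and set $S'=\pi^{-1}(S)$. Write $A(U',x')$ and $A(U',S')$ for the complexes of smooth forms that pull back to zero on $x'$ and on $S'$. Pulling back and forgetting the indices gives a map of complexes
$$
B(\chi)\longrightarrow B'=\bigoplus_{k=0}^mA(U',x')^{\otimes k}\otimes A(U',S').
$$
It is enough to treat the image of the connecting homomorphism of $B'$.

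The kernel $P^\bullet$ of $\Omega^\bullet(U')\to\Omega^\bullet(S')$ computes $H^\bullet(U',S')$. By \eqref{eq:lefschetz}, applied to $\pi_*\C$, it has no cohomology in degrees $\le p-2$. So it is quasi-isomorphic to the subcomplex $Q^\bullet$ that is zero in degrees $\le p-2$, a complement of $dP^{p-2}$ in degree $p-1$, and equal to $P^\bullet$ in degrees $\ge p$. Let $R^\bullet\subset\Omega^\bullet(U')$ be as in \S\ref{sub:iterated}. Then $\bigoplus_{k\le m}R^{\otimes k}\otimes Q$ is a subcomplex of $B'$. The inclusion is a quasi-isomorphism on each graded piece of the filtration by $k$, so we may work in this subcomplex.

For reasons of degree, an element of degree $p-1$ in it has the form
$$
c=\sum_\nu w_\nu|\eta_\nu,
$$
where the $\eta_\nu\in Q^{p-1}$ are linearly independent and the $w_\nu$ are combinations of words in $R^1$ of length at most $m$. A class in the image of the connecting homomorphism is represented by $\gamma=Dc$, for some such $c$ with $Dc$ in the summand $k=0$.

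Separate the terms of $Dc$ according to the degree of their last letter. Those of degree $p-1$ add up to $\sum Dw_\nu|\eta_\nu$. They must cancel, so $w_\nu\in\cI_m$ for all $\nu$. By \eqref{eq:bar} and \eqref{eq:nabla}, the terms of degree $p$ then give
$$
\nabla\Big(\sum_\nu\eta_\nu\otimes w_\nu\Big)=\gamma\otimes1
$$
in the de Rham complex of $\cE_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
The condition is sufficient, because iterated integrals are Liouvillian. Conversely, let $\omega$ have a Liouvillian primitive. By Lemma~\ref{lem:massey} and Proposition~\ref{prop:torsion}, the class $[\omega]$ lies in the sum of the images of finitely many $\delta_\chi$ with $\chi$ of finite order. Choose one cover $U'\to U$ that trivializes all these characters. Lemma~\ref{lem:unipotent} gives
\begin{equation}\label{eq:vanishing}
[\omega\otimes1]=0\quad\text{in }H^p(U',\cE_m).
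\end{equation}
This group is computed by algebraic forms. Hence $\omega\otimes1=\nabla(\sum\eta_\nu\otimes w_\nu)$ with $\eta_\nu\in\Omega^{p-1}(U')$ and $w_\nu\in\cI_m$. Setting $I_\nu=\int w_\nu$, we get $\omega=d(\sum I_\nu\eta_\nu)$.
\end{proof}

\section{Forms of the first kind}\label{sec:firstkind}

In this section, $X$ is a projective manifold. We use the following facts from \cite{Del71}. Morphisms of mixed Hodge structures are strict for the weight filtration. If $U'$ is a dense open subset of a projective manifold $Y$, then $H^i(U')$ has weights $\ge i$, and $W_iH^i(U')$ is the image of $H^i(Y)$. Moreover, $H^0(Y,\Omega_Y^i)$ injects into $H^i(U')$.

\begin{proof}[Proof of Theorem~\ref{thm:firstkind}]
Holomorphic forms on $Y$ are closed. So if $f^*\omega=\sum\theta_i\wedge\eta_i$, then $\sum(\int\theta_i)\eta_i$ is a Liouvillian primitive.

Conversely, suppose that $\omega$ has a Liouvillian primitive. Take $U'$ as in \eqref{eq:vanishing}, and a smooth projective compactification $Y$ of $U'$ such that $U'\to X$ extends to a morphism $f:Y\to X$. The class $[\omega]$ lies in $W_pH^p(U')$. By \eqref{eq:vanishing} and strictness, it is the image of a class
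$$
b\in W_pH^{p-1}(U',\cE_m/\cE_0)
$$
under the connecting homomorphism.

The variation $\cE_m/\cE_1$ is a successive extension of constant mixed Hodge structures of weights $\ge2$. Hence $H^{p-1}(U',\cE_m/\cE_1)$ has weights $\ge p+1$, and $b$ maps to zero in it. By strictness again, $b$ comes from
$$
W_pH^{p-1}(U',\cE_1/\cE_0)=W_1H^1(U')\otimes W_{p-1}H^{p-1}(U').
$$
By \eqref{eq:nabla}, the connecting homomorphism on this space is the cup product, up to sign. We obtain classes $\alpha_i\in H^1(Y)$ and $\beta_i\in H^{p-1}(Y)$ with
$$
[f^*\omega]-\sum_i\alpha_i\cup\beta_i\ \in\ \ker\big(H^p(Y)\to H^p(U')\big).
$$
This kernel is a Hodge substructure with no component of type $(p,0)$. Therefore $f^*\omega=\sum\alpha_i^{1,0}\wedge\beta_i^{p-1,0}$.
\end{proof}

To apply the theorem, we need an obstruction that is valid on all covers at once. Let $G$ be the Tannakian group, for the Betti realization, of motives over $\C$ defined by absolute Hodge cycles. We recall its properties from \cite[Proposition 2.9]{Del82} and \cite[\S6]{DM82}.
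\begin{itemize}
\item[-] The group $G$ is pro-reductive. It acts on the rational cohomology of every projective manifold. Pullbacks, cup products, and pushforwards by generically finite surjective morphisms are equivariant.
\item[-] The cocharacter that defines the Hodge decomposition takes values in $G_\C$. In particular, the image of $G$ contains the Mumford--Tate group.
\item[-] If $X$ is defined over a number field, then an open subgroup of the Galois group acts on $H^\bullet(X,\Q_\ell)$ through the $\Q_\ell$-points of the image of $G$.
\end{itemize}
For a $G$-stable subspace $H\subset H^p(X,\Q)$, let $\gfr_H\subset\End(H_\C)$ be the Lie algebra of the image of $G_\C$. The next argument adapts Deligne's way of showing that a Hodge structure does not come from abelian varieties \cite[\S7]{Del72}.

\begin{prop}\label{prop:obstruction}
Suppose that $\gfr_H$ has a simple ideal $\hfr$ that acts irreducibly on $H_\C$ and contains a nonzero element of Hodge type $(k,-k)$ with $k\ge2$. Then no nonzero form in $H^{p,0}$ has a Liouvillian primitive.
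\end{prop}

\begin{proof}
Assume that $0\ne\omega\in H^{p,0}$ has one, and write $f^*\omega=\sum\theta_i\wedge\eta_i$ as in Theorem~\ref{thm:firstkind}. Set $A=H^1(Y,\Q)$ and $B=H^{p-1}(Y,\Q)$. Compose the cup product with $f_*$ and with an equivariant projection onto $H$. This gives a $G$-equivariant map
$$
\phi:A\otimes B\longrightarrow H,\qquad \phi\Big(\sum\theta_i\otimes\eta_i\Big)=(\deg f)\,\omega\neq0.
$$
So $\phi(\theta\otimes\cdot)\ne0$ for some $\theta\in A^{1,0}$. Since $\phi$ is real, the map $\phi(\bar\theta\otimes\cdot):B_\C\to H_\C$ is nonzero as well.

The Lie algebra of the image of $G_\C$ on $(A\oplus B\oplus H)_\C$ is reductive and surjects onto $\gfr_H$. It therefore has an ideal that maps isomorphically onto $\hfr$, and we identify the two. This ideal is stable under the Hodge cocharacter, so the map $\hfr\to\End(A_\C)$ preserves Hodge types. The target has no component of type $(k,-k)$. As $\hfr$ is simple, it acts trivially on $A_\C$.

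It follows that $\phi(\bar\theta\otimes\cdot)$ is $\hfr$-equivariant, and hence surjective. On the other hand, $\bar\theta$ has type $(0,1)$, so the image of this map lies in $\bigoplus_{a<p}H^{a,p-a}$. This contradicts $H^{p,0}\neq0$.
\end{proof}

\begin{ex}\label{ex:groups}
Suppose that $p=3$, $H^{3,0}\ne0$, and that the derived algebra of $\gfr_H$ is $\mathfrak{sp}(H_\C)\cong\operatorname{Sym}^2H_\C$. This algebra has a component of type $(3,-3)$, so the proposition applies.

Now let $X\subset\PP^3$ be a very general surface of degree $\ge5$, and let $H$ be its primitive cohomology. By \cite{Bea86} and \cite[Proposition 7.5]{Del72}, the derived algebra is $\mathfrak{so}(H_\C)\cong\bigwedge^2H_\C$. It has a component of type $(2,-2)$, because $h^{2,0}\ge2$. So no nonzero holomorphic $2$-form on $X$ can be integrated by quadratures.
\end{ex}

\begin{rem}\label{rem:limits}
A Fermat hypersurface is dominated by a product of curves \cite{SK79}, so all its holomorphic forms have Liouvillian primitives. The same holds for a projective K3 surface whenever its $2$-form comes from an abelian variety through an algebraic correspondence. Indeed, on a cover that splits the correspondence, the form is a sum of pullbacks from the abelian variety. The Hodge conjecture, applied to the Kuga--Satake construction, predicts that such a correspondence always exists.
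\end{rem}

\section{Calabi--Yau threefolds over the rational numbers}\label{sec:CY}

We first relate metrics to primitives. The $1$-forms in the next proof are the differentials of Bochner's coordinates \cite{Boc47}. Their relation with the volume form of an Einstein metric was exploited by Hulin \cite{Hul00}.

\begin{lem}\label{lem:metric}
Let $X$ be a projective manifold of dimension $n\ge2$ with a nowhere vanishing holomorphic $n$-form $\omega$. If a Ricci-flat K\"ahler metric on $X$ is Liouvillian on some open set, then $\omega$ has a Liouvillian primitive.
\end{lem}

\begin{proof}
Write $\omega=h(z)\,dz_1\wedge\dots\wedge dz_n$. The function $\log(\det(g_{ij})/|h|^2)$ is globally defined and pluriharmonic, hence constant. Rescale $\omega$ to make it zero. By analytic continuation from the totally real locus $w=\bar z$, this equation and the K\"ahler condition give
$$
\det\big(g_{ij}(z,w)\big)=h(z)\bar h(w),\qquad
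\frac{\partial g_{ij}}{\partial z_k}=\frac{\partial g_{kj}}{\partial z_i}.
$$

Take a Liouvillian tower on $X\times\overline X$ that contains the $g_{ij}$. It is described by finitely many relations: monic algebraic equations, and formulas for $dy_s$ or $dy_s/y_s$. Their coefficients, and the $g_{ij}$, are rational expressions in the generators. Choose a nearby point $(z_0,w_0)$ where all the generators are holomorphic, and where neither $\bar h$ nor any denominator vanishes. The relations can then be restricted to $w=w_0$. Hence the functions $g_{ij}(z,w_0)$ lie in a Liouvillian field on $X$.

The forms $\beta_j=\sum_ig_{ij}(z,w_0)\,dz_i$ are closed. So $\xi=\int\beta_1$ is Liouvillian, and
\[
d(\xi\,\beta_2\wedge\dots\wedge\beta_n)=\beta_1\wedge\dots\wedge\beta_n=\bar h(w_0)\,\omega.\qedhere
\]
\end{proof}

Next we consider the Dwork family. We recall the following from \cite[\S1]{HST10}. The family is smooth and proper over the complement, in $\PP^1_{\Z[1/5]}$, of the divisor $\Sigma=\{\psi^5=1\}\cup\{\infty\}$. Let $H\subset H^3(X_\psi,\Q)$ be the subspace invariant under the group $\{(\zeta_i)\in\mu_5^5\mid\prod\zeta_i=1\}$. It is symplectic of dimension $4$, and $H_\C$ contains the volume form. The local monodromy on $H$ is a nontrivial transvection at each fifth root of unity, and it is unipotent with a single Jordan block at $\infty$. The space $H$ is $G$-stable, since it is cut out by automorphisms.

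\begin{prop}\label{prop:dwork}
If $\psi\in\Q\setminus\Z[\frac15]$, then the derived algebra of $\gfr_H$ is $\mathfrak{sp}_4$.
\end{prop}

\begin{proof}
Write $\psi=a/b$ in lowest terms, with $b\ge2$. By assumption, some prime $q\ne5$ divides $b$. The integer
$$
\Phi=a^4+a^3b+a^2b^2+ab^3+b^4
$$
divides $a^5-b^5$ and is prime to $b$. We have $\Phi\ge\frac12\max(|a|,b)^4\ge8$. If $5$ divides $\Phi$, then $a\equiv b\pmod 5$ and $\Phi\equiv5b^4\not\equiv0\pmod{25}$. Hence $\Phi$ has a prime factor $q'\ne5$. Thus $\psi$ reduces to $\infty$ modulo $q$, and to a fifth root of unity modulo $q'$.

Choose a prime $\ell\nmid5qq'$. The spaces $H\otimes\Q_\ell$ form a lisse sheaf on the complement of $\Sigma$ over $\Z[1/5\ell]$, and $\Sigma$ is \'etale over this ring. Let $t$ be a local equation of $\Sigma$ at the reduction of $\psi$ modulo $q$. By Abhyankar's lemma \cite[XIII, \S5]{SGA1}, the finite \'etale covers of the complement of $\Sigma$ in the strict localization at this point are obtained by extracting roots of $t$ of order prime to $q$. Since $t(\psi)$ has positive valuation, some element of the inertia group at $q$ acts on $H\otimes\Q_\ell$ as a conjugate of a nonzero power of the local monodromy at $\infty$. The same argument applies at $q'$.

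A power of each of these two Galois elements lies in the image of $G$. Taking logarithms, we find in $\gfr_H$ a nilpotent element with a single Jordan block, and a nilpotent element of rank one. The action of $\gfr_H$ on $H_\C$ is semisimple, so the first element forces it to be irreducible. The derived algebra is then an irreducible semisimple subalgebra of $\mathfrak{sp}_4$. It is either $\mathfrak{sp}_4$, or $\mathfrak{sl}_2$ acting on $\operatorname{Sym}^3\C^2$. The latter contains no nilpotent element of rank one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:metrics}]
By Lemma~\ref{lem:metric}, Proposition~\ref{prop:obstruction} and Example~\ref{ex:groups}, it is enough to find a $G$-stable subspace $H\subset H^3(X,\Q)$ with $H^{3,0}\ne0$ such that the derived algebra of $\gfr_H$ is $\mathfrak{sp}(H_\C)$. For the Dwork quintics, this is Proposition~\ref{prop:dwork}. In the other two cases, we take $H=H^3(X,\Q)$. The group $G$ preserves the intersection form up to scalars. So it suffices to show that the Zariski closure of the Galois image contains the symplectic group.

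Let $X$ be a rigid Calabi--Yau threefold over $\Q$. Then $\dim H=2$, and the Galois representation on $H\otimes\Q_\ell$ is attached to a newform of weight $4$ with rational coefficients \cite{GY11}. If this form has no complex multiplication, then the Galois image is open in $\operatorname{GL}_2(\Q_\ell)$ by \cite[\S5]{Rib77}.

Finally, the geometric monodromy group of the family of all smooth quintic threefolds is Zariski dense in $\operatorname{Sp}(H)$ \cite{Bea86}. Fix $\ell$. By Serre's form of Hilbert's irreducibility theorem \cite[\S10.6]{Ser89}, at every rational point of the base outside a thin set, the Galois image is the whole image of the arithmetic fundamental group. In particular, it contains the geometric monodromy group.
\end{proof}

\begin{thebibliography}{ACPW}

\bibitem[ACPW]{ACPW} W.~Aziz, C.~Christopher, C.~Pantazi and S.~Walcher, \emph{Liouvillian integrability of vector fields in higher dimensions}, arXiv:2512.15522.

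\bibitem[Bea86]{Bea86} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, in Lecture Notes in Math. 1194, Springer, 1986.

\bibitem[BHJ]{BHJ} P.~Berglund, T.~H\"ubsch and V.~Jejjala, \emph{What to do with a Ricci-flat Calabi--Yau metric?}, arXiv:2605.23900.

\bibitem[Boc47]{Boc47} S.~Bochner, \emph{Curvature in Hermitian metric}, Bull. Amer. Math. Soc. 53 (1947).

\bibitem[BW20]{BW20} N.~Budur and B.~Wang, \emph{Absolute sets and the decomposition theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[CR75]{CR75} B.~F. Caviness and M.~Rothstein, \emph{A Liouville theorem on integration in finite terms for line integrals}, Comm. Algebra 3 (1975).

\bibitem[Che77]{Che77} K.-T. Chen, \emph{Iterated path integrals}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem[CCW]{CCW} S.~Chen, D.~A. Cox and Y.~Wang, \emph{Symbolic integration of differential forms: from Abel to Zeilberger}, arXiv:2601.00721.

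\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[Del72]{Del72} P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3}, Invent. Math. 15 (1972).

\bibitem[Del82]{Del82} P.~Deligne, \emph{Hodge cycles on abelian varieties}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[DG05]{DG05} P.~Deligne and A.~Goncharov, \emph{Groupes fondamentaux motiviques de Tate mixte}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).

\bibitem[DM82]{DM82} P.~Deligne and J.~S. Milne, \emph{Tannakian categories}, in Lecture Notes in Math. 900, Springer, 1982.

\bibitem[Don09]{Don09} S.~K. Donaldson, \emph{Some numerical results in complex differential geometry}, Pure Appl. Math. Q. 5 (2009).

\bibitem[DKLR]{DKLR} M.~R. Douglas, R.~L. Karp, S.~Lukic and R.~Reinbacher, \emph{Numerical Calabi--Yau metrics}, J. Math. Phys. 49 (2008), arXiv:hep-th/0612075.

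\bibitem[EK20]{EK20} H.~Esnault and M.~Kerz, \emph{Arithmetic subspaces of moduli spaces of rank one local systems}, Camb. J. Math. 8 (2020). Numbering as in arXiv:1902.02961.

\bibitem[GM88]{GM88} M.~Goresky and R.~MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[GY11]{GY11} F.~Q. Gouv\^ea and N.~Yui, \emph{Rigid Calabi--Yau threefolds over $\Q$ are modular}, Expo. Math. 29 (2011).

\bibitem[Gro66]{Gro66} A.~Grothendieck, \emph{On the de Rham cohomology of algebraic varieties}, Publ. Math. IH\'ES 29 (1966).

\bibitem[SGA1]{SGA1} A.~Grothendieck and M.~Raynaud, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[HZ87]{HZ87} R.~Hain and S.~Zucker, \emph{Unipotent variations of mixed Hodge structure}, Invent. Math. 88 (1987).

\bibitem[HST10]{HST10} M.~Harris, N.~Shepherd-Barron and R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy}, Ann. of Math. 171 (2010).

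\bibitem[Hul00]{Hul00} D.~Hulin, \emph{K\"ahler--Einstein metrics and projective embeddings}, J. Geom. Anal. 10 (2000).

\bibitem[KTZ]{KTZ} S.~Kachru, A.~Tripathy and M.~Zimet, \emph{K3 metrics from little string theory}, arXiv:1810.10540.

\bibitem[Rib77]{Rib77} K.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, in Lecture Notes in Math. 601, Springer, 1977.

\bibitem[Ros76]{Ros76} M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J. Math. 65 (1976).

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. 26 (1990).

\bibitem[Ser89]{Ser89} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg, 1989.

\bibitem[SK79]{SK79} T.~Shioda and T.~Katsura, \emph{On Fermat varieties}, T\^ohoku Math. J. 31 (1979).

\bibitem[Sim93]{Sim93} C.~Simpson, \emph{Subspaces of moduli spaces of rank one local systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 26 (1993).

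\bibitem[Sin92]{Sin92} M.~F. Singer, \emph{Liouvillian first integrals of differential equations}, Trans. Amer. Math. Soc. 333 (1992).

\end{thebibliography}

\end{document}
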